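\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{stheorem}{Sample Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}

\title[Young tableaux in higher dimensions]{Limit shapes and Gaussian fluctuations for standard Young tableaux in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniformly random standard Young tableaux on $d$-dimensional diagrams. For $d\ge3$ no hook formula, character theory or determinantal structure is known for them. For every straight or skew macroscopic shape we prove a variational principle and convergence to a limiting surface. For $d\ge3$ we prove that the global fluctuations are Gaussian, with no regularity assumption on the shape. As an application, the analogue of the Plancherel measure on $d$-dimensional diagrams has a limit shape in every dimension.
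\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The global behavior of random Young diagrams and tableaux in the plane is known at two levels. The law of large numbers (LLN) goes back to Logan--Shepp \cite{LS} and Vershik--Kerov \cite{VK} for diagrams, and to Biane \cite{Bi} and Pittel--Romik \cite{PR} for tableaux. The central limit theorem (CLT) is due to Kerov for diagrams \cite{IO}, and was recently obtained for tableaux by Raposo \cite{Ra}. All of these works use exact formulas coming from the symmetric group.

A standard tableau is an increasing numbering of the boxes of a diagram, and this definition makes sense in any dimension. For $d=3$ the diagrams are plane partitions and the tableaux are called solid. None of the exact formulas is known to survive, and solid tableaux have mostly been studied by computer \cite{EZ,DV}. In this paper we show that both the LLN and the CLT survive. Here is the simplest case.

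\begin{stheorem}[Example \ref{ExCube}]
Let $d\ge3$ and let $L$ be a uniformly random increasing bijection from $\{1,\dots,N\}^d$ to $\{1,\dots,N^d\}$. As $N\to\infty$, the function $N^{-d}L(\lceil Nx\rceil)$ converges to a deterministic surface, and $X=\sum_x x_1L(x)$ satisfies
\[
\frac{X-\E X}{\sqrt{\Var X}}\Longrightarrow\mathcal N(0,1).
\]
\end{stheorem}

Our theorems cover all straight and skew shapes of positive macroscopic volume and all smooth linear statistics. We also treat random shapes. Under the weight $\dim(\lambda)^2$, where $\dim(\lambda)$ counts standard tableaux, $d$-dimensional diagrams have a limit shape. This extends the existence part of the Logan--Shepp--Vershik--Kerov theorem to every dimension.

The mechanism behind the CLT is as follows. Rescale the entries of a tableau with $n\asymp N^d$ boxes to $[0,1]$. A linear statistic is Gaussian if the tableau responds linearly to forces of size $n^{-1/2}$. By a maximum principle, such forces move every entry by $O(n^{-1/2})$. For $d\ge3$ this is much less than the typical spacing $1/N$ between neighboring entries, so the response should be linear.

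It is not enough to know this spacing at most boxes. In a general poset, one tight relation can destroy Gaussianity, as happens for two chains joined by a single relation between their midpoints. Most of our work therefore goes into a lower bound on the spacing at \emph{every} box whose expected entry is not extreme (Theorem \ref{ThmSpacing}).

We do not identify the covariance. We expect the limit to be the Gaussian free field given by the second variation of our variational problem, conditioned as in \cite{Ra}. What we prove is that the standardized statistics converge to a Gaussian, that their variance is $n^{1-o(1)}$, and that every limit point of the field on the scale $\sqrt n$ is Gaussian. Our proof of the CLT does not cover $d=2$, where $n^{-1/2}$ and $1/N$ are comparable.

\subsection{Previous work on the subject}
We list the closest results and the ideas that we borrow.
\begin{itemize}
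\item \textbf{Exact methods.} Besides \cite{IO,Ra}, planar tableaux have been studied through determinantal processes \cite{BBFM}. For the related lozenge tilings, Gaussian free field limits on large classes of domains were obtained in \cite{BGG,Hu}. These methods are specific to the plane.
\item \textbf{Variational methods.} For $d=2$ the variational principle for skew tableaux is due to Sun \cite{Su}; see also \cite{Go,MPT}. Our proof follows the general scheme of \cite{CKP,Sh}, and uses the Brunn--Minkowski inequality to smooth profiles.
\item \textbf{Gradient models.} CLTs for smooth, uniformly convex interactions are proved in \cite{NS,GOS,Mi}. From this theory we take the coupling of Langevin dynamics and its energy estimate \cite{FS,Mi}. For tableaux the interaction is a hard constraint, and no ellipticity or regularity of the limiting surface is available in advance.
\item \textbf{Convexity and correlation inequalities.} We use the Neumann problem on a convex body as in \cite{Kl}, observation through Gaussian noise as in stochastic localization \cite{El}, Sheffield's cluster swapping \cite{Sh}, Newman's covariance comparison \cite{Ne}, and a promotion argument of Edelman--Hibi--Stanley \cite{EHS}. The proof of Theorem \ref{ThmSpacing} is an iteration in the style of De Giorgi.
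\end{itemize}

\subsection{Organization of the article}
Section \ref{SecMain} states the main results and Section \ref{SecApp} the applications. The spacing estimate is proved in Section \ref{SecSpacing}, the LLN in Section \ref{SecLLN}, and the CLT in Section \ref{SecCLT}. Section \ref{SecProofApp} treats random shapes.

\section{Main results}\label{SecMain}

\subsection{Preliminaries}
Fix $d\ge2$ and order $\Z^d$ coordinatewise. A \emph{diagram} is a finite down-set of $\{1,2,\dots\}^d$. A \emph{skew diagram} is a finite set $P\subset\Z^d$ such that $x\le y\le z$ and $x,z\in P$ imply $y\in P$. We put $n=|P|$, and write $x\lessdot y$ if $x,y\in P$ and $y=x+e_i$ for some $i$. A \emph{standard tableau} is an increasing bijection $L:P\to\{1,\dots,n\}$, and $\dim(P)$ is the number of them. Throughout, $L$ is uniformly random.

Let $\mathcal O(P)$ be the polytope of monotone (weakly increasing) functions $P\to[0,1]$. Its volume is $Z(P)=\dim(P)/n!$. The \emph{Poissonized tableau} $T=T^P$ is a uniform point of $\mathcal O(P)$. Equivalently, $T(x)=U_{L(x)}$, where $U_1<\dots<U_n$ are uniform order statistics independent of $L$. We write $T_x$ or $T(x)$ interchangeably. Outside $P$ we set $T=1$ at points lying above some box of $P$, and $T=0$ elsewhere. The extension is monotone on $\Z^d$.

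Constants $C,c$ may depend on $d$ and on fixed parameters, but not on $N$ or $P$. We use three standard tools.

\smallskip
\noindent\textbf{(T1)} \emph{FKG inequality} \cite{KR}. Under a product measure on $\R^P$ conditioned on monotonicity, increasing functions are positively correlated. In particular, reweighting by a decreasing function lowers the measure in the stochastic order $\preceq$. Thus $T^P|_Q\preceq T^Q$ if $Q$ is a down-set of $P$, and $T^P|_Q\succeq T^Q$ if $Q$ is an up-set. Another consequence is Fishburn's inequality \cite{Fi} for diagrams,
\begin{equation}\label{EqFishburn}
Z(\lambda\cup\mu)Z(\lambda\cap\mu)\ge Z(\lambda)Z(\mu).
\end{equation}

\noindent\textbf{(T2)} \emph{Concentration} \cite{BL,BGL}. A probability density $e^{-W}$ on a convex set with $\nabla^2W\ge\rho I$ satisfies $\Var f\le\rho^{-1}\E|\nabla f|^2$, and $1$-Lipschitz functions have Gaussian tails on the scale $\rho^{-1/2}$. Let $\Phi$ be the normal distribution function. Then $G=\Phi^{-1}(T)$ is a standard Gaussian vector conditioned to lie in the convex cone of monotone functions. As $\Phi'\le1$, both $G$ and $T$ satisfy these bounds with $\rho=1$.

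\smallskip
\noindent\textbf{(T3)} \emph{Log-concavity} \cite[Chapters 2--3]{BGVV}. Affine images of a uniform point of a convex body are log-concave. A nonnegative log-concave variable satisfies $\Prob(X>u\E X)\le Ce^{-cu}$ and $\Prob(X<u\E X)\le Cu$. A log-concave density on $\R^m$ with covariance $\Sigma$ is at most $C_m(\det\Sigma)^{-1/2}$. On a convex body in $\R^m$, the standard deviation of a coordinate is at least $c_m$ times the length of its range.

\subsection{Law of large numbers}
We regard boxes as unit cubes, and write $N^{-1}P_N\to\Omega$ if the volume of the symmetric difference tends to $0$. Let $\mathcal S$ be the set of smooth functions $u:\R^d\to(0,1)$ whose first partial derivatives are all positive.

\begin{theorem}\label{ThmLLN}
There is a continuous function $\sigma:(0,\infty)^d\to\R$, with $\sigma(rp)=\sigma(p)+\log r$, such that the following holds. Let $P_N\subset[1,N]^d$ be skew diagrams with $N^{-1}P_N\to\Omega$ and $|\Omega|>0$. Then
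\[
\lim_{N\to\infty}\frac1{N^d}\log\frac{N^n\dim(P_N)}{n!}=S(\Omega):=\sup_{u\in\mathcal S}\int_\Omega\sigma(\nabla u).
\]
All maximizing sequences converge in $L^1(\Omega)$ to the same function $u_\Omega$, and $L(\lceil Nx\rceil)/n\to u_\Omega(x)$ in $L^1(\Omega)$, in probability.
\end{theorem}

Here $L$ may be set to $0$ outside $P_N$.

\subsection{Central limit theorem}
For $\varphi\in C^2([0,1]^d\times[0,1])$, written $\varphi(x,t)$, let
\[
X_N(\varphi)=\sum_{x\in P_N}\varphi\Big(\frac xN,\frac{L(x)}n\Big).
\]

\begin{theorem}\label{ThmCLT}
Let $d\ge3$, and let $P_N\subset[1,N]^d$ be any skew diagrams with $\liminf|P_N|/N^d>0$.
\begin{enumerate}
\item We have $\Var X_N(\varphi)\le Cn$.
\item There is $c_d>0$ such that, if $\Var X_N(\varphi)\ge nN^{-c_d}$, then
\[
\frac{X_N(\varphi)-\E X_N(\varphi)}{\sqrt{\Var X_N(\varphi)}}\Longrightarrow\mathcal N(0,1).
\]
\item Suppose that $N^{-1}P_N\to\Omega$, and that $\partial_t\varphi(x,u_\Omega(x))$ is not almost everywhere on $\Omega$ equal to a measurable function of $u_\Omega(x)$. Then $\Var X_N(\varphi)=n^{1-o(1)}$, so that \textup{(2)} applies.
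\end{enumerate}
\end{theorem}

By (1), (2) and linearity in $\varphi$, the finite-dimensional distributions of the field $n^{-1/2}(X_N-\E X_N)$ are tight, and all their limit points are Gaussian. Some condition is needed in (3), because $X_N(\varphi)$ is deterministic when $\varphi$ depends only on $t$. The same constraint produces the conditioning in \cite{Ra}.

The main input is the following estimate, valid for all $d\ge2$.

\begin{theorem}\label{ThmSpacing}
For $0<\eps<1/40$ there are $k$ and $N_0$, depending only on $d$ and $\eps$, with the following property. If $N\ge N_0$, $P\subset[1,N]^d$ is a skew diagram, and $x\in P$ satisfies $N^{-2\eps^2}\le\E T(x)\le1-N^{-2\eps^2}$, then
\[
\E\big[T(x+ke_i)-T(x)\big]\ge N^{-1-26d\eps}\qquad\text{for }i=1,\dots,d.
\]
\end{theorem}

\section{Applications}\label{SecApp}

\subsection{Height functions and the cube}
Let $H(y,m)$ count the boxes with entry at most $m$ on the diagonal line indexed by $y\in\Z^d/\Z(1,\dots,1)$. For $d=2$ this is the height function of \cite{Ra}. If $\psi$ is smooth, then
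\[
\sum_y\int_0^1\psi(y/N,t)H(y,nt)\,dt=X_N(\varphi),\qquad \varphi(x,s)=\int_s^1\psi(\bar x,t)\,dt,
\]
where $\bar x$ is the class of $x$. So for $d\ge3$ every limit point of $N^{d/2-1}(H-\E H)$, tested against smooth functions, is Gaussian.

\begin{example}\label{ExCube}
Let $P_N=\{1,\dots,N\}^d$ and $\varphi(x,t)=x_1t$. The surface $u_\Omega$ is symmetric in $x_1$ and $x_2$, so $x_1$ is not a function of $u_\Omega(x)$. Theorems \ref{ThmLLN} and \ref{ThmCLT} give the Sample Theorem.
\end{example}

\subsection{Plancherel-type measures}
For $\beta>0$, let $\Prob_{n,\beta}$ be the law on diagrams with $n$ boxes that is proportional to $\dim(\lambda)^\beta$. In the plane, $\beta=2$ gives the Plancherel measure and $\beta=1$ the Gelfand measure. In any dimension, $\beta=1$ gives the shape of a uniformly random standard tableau with $n$ boxes.

\begin{theorem}\label{ThmPlancherel}
For every $d\ge2$ there is a down-set $\Omega_d\subset[0,\infty)^d$ of volume $1$ such that, for every $\beta>0$, we have $n^{-1/d}\lambda\to\Omega_d$ in probability under $\Prob_{n,\beta}$. The diagrams with $n$ boxes that maximize $\dim(\lambda)$ converge to the same set.
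\end{theorem}

\section{Spacing of the entries}\label{SecSpacing}

In this section $P\subset[1,N]^d$ is a skew diagram and $N$ is large.

\subsection{Free and compressed boxes}
Call $x\in P$ \emph{$(k,\delta)$-free} if $\E[T(x+ke_i)-T(x)]\ge\delta$ for all $i$.

\begin{lemma}\label{LemSmallBall}
Given $k$ and $m$, there are $K$ and $C$ such that any set $S$ of at least $K$ boxes, all $(k,\delta)$-free, satisfies
\[
\Prob\big(\max_ST-\min_ST\le\eta\big)\le C(\eta/\delta)^m\qquad\text{for all }\eta>0.
\]
\end{lemma}

\begin{proof}
Let $x$ be free. Put $\Lambda(x)=\{y\in P:|y-x|_\infty<k\}$ and $a=\min_iT(x+ke_i)$. Replacing $T(y)$ by $\max(T(y),a)$ for all $y\ge x$ gives a monotone function that agrees with $T$ outside $\Lambda(x)$. Hence, given the entries outside $\Lambda(x)$, the range of $T(x)$ has length at least $a-T(x)$. By (T3) this exceeds $c\delta$ with probability at least $1/2$. By (T3) again, the expected conditional variance of $T(x)$ is at least $c\delta^2$.

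For $K$ large, $S$ contains boxes $x_0,\dots,x_m$ at mutual $\ell^\infty$-distance at least $2k$. The entries in the sets $\Lambda(x_1),\dots,\Lambda(x_m)$ are independent given all other entries. So the vector $(T(x_j)-T(x_0))_{j=1}^m$ has covariance at least $c\delta^2I$, and its density is at most $C\delta^{-m}$.
\end{proof}

The next lemma improves (T2) by a factor of about $\delta N$ on compressed boxes.

\begin{lemma}\label{LemVariance}
Let $\mathcal K=\{T\in\mathcal O(P):T_x\le a_x\text{ for all }x\}$ with all $a_x>0$, and let $T$ be uniform on $\mathcal K$. Let $N^{-2d}\le\delta\le1$, let $e$ be a coordinate vector, and let $B\subset P$ be such that $\E[T(x+e)-T(x-e)]\le2\delta$ for $x\in B$. If $F=\sum_{x\in B}f_x(T_x)$ with each $f_x$ $1$-Lipschitz, then
\[
\Var F\le C|B|\,\delta N\log^2N.
\]
\end{lemma}

\begin{proof}
Solve $-\Delta g=F-\E F$ on $\mathcal K$ with Neumann boundary conditions. On a bounded convex domain the solution lies in $H^2$ and satisfies $\|\nabla^2g\|\le\|\Delta g\|$, where $\|\cdot\|$ is the $L^2$ norm \cite[Theorems 3.1.1.1 and 3.2.1.3]{Gr}. Thus $V=\nabla g$ satisfies
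\begin{equation}\label{EqNeumann}
\Var F=\E[\nabla F\cdot V],\qquad\|\nabla V\|^2\le\Var F.
\end{equation}
The boundary condition says that $V_x=V_y$ on a facet $\{T_x=T_y\}$, and that $V_x=0$ on a facet where $T_x$ is constant.

Let $w_x$ be the length of the segment over which $T_x$ can vary when the other entries are fixed. For $x\lessdot y$, let $Q_{xy}$ be the integral of $V_x^2=V_y^2$ over $\mathcal K\cap\{T_x=T_y\}$ with respect to the coordinates other than $T_x$, divided by $\vol\mathcal K$. Integration along the segments gives
\[
\E\,\partial_x(V_x^2)=\sum_{y\gtrdot x}Q_{xy}-\sum_{y\lessdot x}Q_{yx}.
\]
Multiply by $|x|_1\le dN$ and sum over $x$. Since $|y|_1-|x|_1=1$ for $x\lessdot y$, we get $\sum Q_{xy}\le2dN\|V\|\|\nabla V\|$. Similarly, the boundary terms cancel in $\sum_x\E\,\partial_x(T_xV_x^2)$. This sum is therefore $0$, which gives $\|V\|\le2\|\nabla V\|$. Hence $\sum Q_{xy}\le4dN\|\nabla V\|^2$.

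Put $\delta'=\delta\log^2N$. Comparing $V_x$ with its value at the upper end of the segment gives
\[
\E[V_x^2;w_x\le\delta']\le2\delta'\sum_{y\gtrdot x}Q_{xy}+2\delta'^2\,\E(\partial_xV_x)^2.
\]
The sum of the right side over $x$ is at most $C\delta'N\|\nabla V\|^2$. For $x\in B$ we have $w_x\le T(x+e)-T(x-e)$, so $\Prob(w_x>\delta')\le Ce^{-c\log^2N}\le\delta'$ by (T3). Applying the Cauchy--Schwarz inequality on each of the two events,
\[
\Var F\le\sum_{x\in B}\E|V_x|\le C(|B|\delta'N)^{1/2}\|\nabla V\|.
\]
The claim now follows from \eqref{EqNeumann}.
\end{proof}

\subsection{Counting compressed boxes}
We now bound the number of compressed boxes inside a tableau by the amount of compression near its upper boundary.

\begin{proposition}\label{PropCount}
Let $k\ge1$, let $e$ be a coordinate vector, and let $N^{-2d}\le\delta\le\tau/4\le1/8$. Put
\[
D=\{x\in P:x+ke\in P\},\qquad\mathcal E(P)=\sum_{x\in D}\Prob(T_x>1-2\delta).
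\]
Let $B(P)$ be the set of $x\in D$ such that
\[
\Prob(\tau^2\le T_x\le1-\tau)\ge\tfrac12\quad\text{and}\quad\E[T(x+ke)-T(x-e)]\le\tfrac14\delta\tau^2.
\]
Then $|B(P)|\le C\tau^{-5}N(\log N)^3\,\mathcal E(P)$.
\end{proposition}

\begin{proof}
For $0\le s\le2\delta$, let $\Prob_s$ be the law of $T$ conditioned on $\{T\le1-s\text{ on }D\}$, and let $e^{-\ell(s)}$ be the probability of this event. The function $\ell$ is nonnegative, and it is convex by the Brunn--Minkowski inequality. Put $t=1-\tau$, $B=B(P)$ and $F=\sum_{x\in B}\min(T_x,t)$. We estimate $\E_0F-\E_\delta F$ from both sides.

\emph{Step 1: $\ell(2\delta)\le C\mathcal E(P)\log N$.} Let $a=1-2\delta$. List the down-set $D$ as $x_1,x_2,\dots$ in an order compatible with $\le$, and let $A_j=\{T_{x_1},\dots,T_{x_j}\le a\}$. By (T1), $\Prob(A_j\mid A_{j-1})\ge1-\Prob(T_{x_j}>a)$.

The probability that $\{x\in P:T_x\le a\}$ equals a given down-set $Q$ is proportional to
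\[
a^{|Q|}(1-a)^{n-|Q|}Z(Q)Z(P\setminus Q).
\]
If $Q$ contains $x_1,\dots,x_{j-1}$ but not $x_j$, then $Q\cup\{x_j\}$ is a down-set, and its weight is at least $1/n$ times that of $Q$. So we also have $\Prob(A_j\mid A_{j-1})\ge1/(n+1)$. Together the two bounds give $-\log\Prob(A_j\mid A_{j-1})\le C\Prob(T_{x_j}>a)\log N$. Now sum over $j$.

\emph{Step 2: the lower bound.} In $P$, the set $D$ is a down-set and $D+ke$ is an up-set. By (T1), the law of $T|_D$ under $\Prob_\delta$ is dominated by that of $(1-\delta)T^D$. The latter is dominated by the law of $(1-\delta)T(\cdot+ke)|_D$ under $\Prob_0$. Therefore
\begin{equation}\label{EqLower}
\E_0F-\E_\delta F\ge\sum_{x\in B}\Big(\delta\,\E[T_x;T_x\le t]-\E[T(x+ke)-T(x)]\Big)\ge\tfrac14\delta\tau^2|B|.
\end{equation}

\emph{Step 3: the variance of $F$.} Conditioning $\Prob_s$ further on $\{T\le1-s\text{ on }P\}$ gives the law of $(1-s)T$. So (T1) yields $(1-s)\E_0T_y\le\E_sT_y\le\E_0T_y$ for all $y\in P$. Thus Lemma \ref{LemVariance} applies under $\Prob_s$ for $s\le\delta$, and
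\begin{equation}\label{EqVarF}
\Var_sF\le C|B|\delta N\log^2N.
\end{equation}

\emph{Step 4: the upper bound.} Let $Q=\{x\in P:T_x>t\}$ and $0<s\le\delta$. Consider the volume of the set of monotone functions on $Q$ with values in $[t,b]$ that are at most $a$ on $D\cap Q$. Let $R$ and $R'$ be its logarithmic derivatives in $a$ and in $b$, at $(a,b)=(1-s,1)$. If $h$ is a function of $Q$ and of the entries outside $Q$, then
\begin{equation}\label{EqScore}
-\partial_s\E_sh=\Cov_s(h,R).
\end{equation}
Given $Q$, the number $R$ is the density of $\max_{D\cap Q}T$ at its upper endpoint $1-s$, and $R'$ is the density of $\max_{Q\setminus D}T$ at $1$. By (T1) both increase when the up-set $Q$ grows. So both are increasing functions of $T$. The volume is homogeneous of degree $|Q|$ in $(a-t,b-t)$, whence
\begin{equation}\label{EqEuler}
(1-s-t)R+(1-t)R'=|Q|.
\end{equation}
Since $\Cov_s(R,R')\ge0$ by (T1), equations \eqref{EqEuler} and \eqref{EqScore} give
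\[
\Var_sR\le\frac2\tau\Cov_s(R,|Q|)=-\frac2\tau\,\partial_s\E_s|Q|.
\]
The means $\E_sR=\ell'(s)$ and $\E_sR'$ do not depend on $t$. Taking expectations in \eqref{EqEuler}, for our $t$ and for $t=0$, we find $\E_s|Q|=(1-t)n-st\,\ell'(s)$. By convexity of $\ell$,
\[
\int_0^\delta\Var_sR\,ds\le\frac2\tau\,\delta\,\ell'(\delta)\le\frac2\tau\,\ell(2\delta).
\]
Apply \eqref{EqScore} to $h=F$, and use the Cauchy--Schwarz inequality, \eqref{EqVarF} and Step 1. This gives
\[
(\E_0F-\E_\delta F)^2\le C\tau^{-1}\delta^2|B|N(\log N)^3\,\mathcal E(P).
\]
Comparison with \eqref{EqLower} finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{ThmSpacing}}
Put
\[
\tau=N^{-3\eps^2},\qquad\tau_j=\tau(\log N)^{4j},\qquad\delta_j=N^{-1-\eps}\tau^{4j},\qquad J=\lceil2d/\eps\rceil+1.
\]
We will choose integers $k_0=1,k_1,\dots,k_J$ depending only on $d$ and $\eps$. Call a pair $(x,i)$ \emph{$j$-bad} if
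\[
\tau\le\E T_x\le1-\tau_j\quad\text{and}\quad\E[T(x+k_je_i)-T(x)]<\delta_j.
\]
Let $b_j$ be the number of $j$-bad pairs. We claim that
\begin{equation}\label{EqIteration}
b_{j+1}\le N^{-\eps/2}b_j+N^{-1}\qquad(0\le j<J).
\end{equation}
Since $b_0\le dN^d$, this forces $b_J=0$. As $\tau_J\le N^{-2\eps^2}$ and $\delta_J\ge N^{-1-26d\eps}$, the theorem follows.

Fix $j$ and $e=e_i$, and put $\delta=\delta_j\tau$. By Lemma \ref{LemSmallBall} we can choose $k$ so that the entries of any $k+1$ boxes that are $(k_j,\delta_j)$-free lie within $2\delta$ of each other with probability at most $N^{-10d}$. Set $k_{j+1}=k+1$.

Let $P^t=\{x\in P:T_x\le t\}$. This is a random skew diagram, and given $P^t$, the restriction of $T/t$ to it is its Poissonized tableau. We apply Proposition \ref{PropCount} to $P^t$, with parameters $k,e,\delta,\tau$. We have
\[
\E\,\mathcal E(P^t)=\sum_{x:\ x,\,x+ke\in P}\Prob\big(t(1-2\delta)<T(x)\le T(x+ke)\le t\big).
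\]
Average this over $t\in I=[1-2\tau_j\log^3N,\,1-\tau_j\log^3N]$. For fixed $x$ and $T$, the event holds for a set of $t\in I$ of measure at most $4\delta$. This set is empty unless the entries on the segment $x,x+e,\dots,x+ke$ lie in $[1/2,1-\tau_j\log^3N]$ and within $2\delta$ of each other.

If some box of the segment has expected entry outside $[\tau,1-\tau_j]$, the latter event has probability at most $N^{-10d}$ by (T3). If there is no such box and no box of the segment belongs to a $j$-bad pair, the same bound holds by the choice of $k$. At most $(k+1)b_j$ segments remain. Since $|I|\ge\tau$, there is a deterministic $t\in I$ with $\E\,\mathcal E(P^t)\le C(\delta_jb_j+N^{-9d})$. For this $t$,
\begin{equation}\label{EqEB}
\E|B(P^t)|\le\tau^{-6}N(\delta_jb_j+N^{-9d}).
\end{equation}

Now let $(x,i)$ be $(j+1)$-bad and put $x'=x+(k+1)e$. Then $x'\in P$, because otherwise $T(x')=1$ and the expected increment would be at least $\tau_{j+1}$. By the lower tail bound in (T3), applied to $T_x$ and $1-T_x$, and by Markov's inequality for the increment, the event
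\[
\tau^2\le T(x)\le T(x')\le t(1-\tau)
\]
has probability $1-o(1)$. So with probability $1-o(1)$ its conditional probability given $P^t$ is at least $1/2$, which forces $x,x'\in P^t$. Also $\delta_{j+1}=\delta\tau^3$, so with probability $1-o(1)$ we have $\E[T(x')-T(x)\mid P^t]\le\delta\tau^2/8$. When both hold, $x+e\in B(P^t)$.

Thus the number of such $x$ is at most twice the right side of \eqref{EqEB}. Sum over $i$. Since $\tau^{-6}N\delta_j\le N^{-\eps+18\eps^2}$ and $18\eps<1/2$, we obtain \eqref{EqIteration}. \qed

\medskip
An \emph{$\eta$-cluster} is a connected component of the graph whose edges are the pairs $x\lessdot y$ with $T_y-T_x\le\eta$.

\begin{corollary}\label{CorClusters}
Let $0<\eps<1/40$, $\eta=N^{-1-27d\eps}$ and $\tau_*=N^{-\eps^2}$. There is $K=K(d,\eps)$ such that, with probability at least $1-N^{-21d}$, all $\eta$-clusters of the restriction of $T$ to $\{x:\tau_*<T_x<1-\tau_*\}$ have at most $K$ boxes.
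\end{corollary}

\begin{proof}
By (T3), with probability $1-O(N^{-22d})$ all boxes in this set satisfy the hypothesis of Theorem \ref{ThmSpacing}. There are $O(N^d)$ connected sets of $K+1$ such boxes. If one of them is connected by edges of the graph above, its entries lie within $K\eta$ of each other. Apply Lemma \ref{LemSmallBall} with $m>23/\eps$ and take a union bound.
\end{proof}

\section{LLN: Proof of Theorem \ref{ThmLLN}}\label{SecLLN}

\subsection{Volumes and the surface tension}
\begin{lemma}\label{LemVolumes}
Consider monotone functions with values in $[0,N]$.
\begin{enumerate}
\item On a set of $m$ points covered by $\ell$ chains, they have total volume at most $(eN\ell/m)^m$.
\item Let $A'\subset A\subset[1,N]^d\cap\Z^d$ with $|A\setminus A'|\le qN^d$ and $q\le1/2$. Restricting a set of such functions from $A$ to $A'$ lowers its log-volume by at most $Cq\log(1/q)N^d$.
\item With the same loss, a set $\mathcal K$ of such functions on $A'$ can be replaced by a set of such functions on $A$, each of which is within $qN$ on $A'$ of a member of $\mathcal K$.
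\end{enumerate}
\end{lemma}

\begin{proof}
For disjoint chains of sizes $m_i$ the volume is at most $\prod_iN^{m_i}/m_i!\le(N\ell)^m/m!$, which gives (1). For (2), apply (1) to the fibers with $\ell\le N^{d-1}$. For (3), extend $f\in\mathcal K$ by $\hat f(x)=\max(\{0\}\cup\{f(y):y\in A',\,y\le x\})$. Then take the functions
\[
(1-q)\hat f(x)+\frac q{2d}\big(|x|_1+\xi_x\big),
\]
where $\xi_x=0$ on $A'$ and $\xi_x\in[0,1]$ is arbitrary on $A\setminus A'$.
\end{proof}

A skew diagram $P\subset[1,N]^d$ meets every diagonal line in an interval. It follows that, for $r\ge1$,
\begin{equation}\label{EqBoundary}
\#\{x\in P:\ x+v\notin P\text{ for some }v\in\Z^d,\ |v|_\infty\le r\}\le CrN^{d-1}.
\end{equation}

For $p\in(0,\infty)^d$, let $\mathcal V(p,\eps,\ell)$ be the volume of the set of monotone $f:\{1,\dots,\ell\}^d\to\R$ with $|f(x)-p\cdot x|\le\eps\ell$ for all $x$. Define
\[
\sigma(p)=\inf_{\eps>0}\ \limsup_{\ell\to\infty}\ \ell^{-d}\log\mathcal V(p,\eps,\ell).
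\]
Lemma \ref{LemVolumes}(1) gives $\sigma<\infty$. Allowing each $f(x)-p\cdot x$ to range over $[0,\min_ip_i]$ gives $\sigma(p)\ge\log\min_ip_i$. Scaling gives $\sigma(rp)=\sigma(p)+\log r$, and adding a linear function shows that $\sigma$ is monotone. The last two properties make $\sigma$ continuous.

If $|p'-p|_1\le\eps/2$, then $\mathcal V(p',\eps/2,\ell)\le\mathcal V(p,\eps,\ell)$. By compactness,
\begin{equation}\label{EqUniform}
\ell^{-d}\log\mathcal V(p,\eps,\ell)\le\sigma(p)+o(1)
\end{equation}
as $\ell\to\infty$ and then $\eps\to0$, uniformly for $p$ in compact subsets of $(0,\infty)^d$.

\subsection{The free energy}
For a continuous function $a$ on $[0,1]^d$, let
\[
f_N(a)=N^{-d}\log\Big(N^n\int_{\mathcal O(P_N)}e^{\sum_xa(x/N)T_x}\,dT\Big).
\]

\begin{proposition}\label{PropFree}
We have $f_N(a)\to f(a):=\sup_{u\in\mathcal S}\int_\Omega(\sigma(\nabla u)+au)$.
\end{proposition}

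\begin{proof}
\emph{Lower bound.} Fix $u\in\mathcal S$, and let $c_0>0$ be a lower bound for its partial derivatives on $[0,1]^d$. Given $\eps$, divide $[0,1]^d$ into finitely many cubic cells, such that $|\nabla u-p_j|_\infty\le\eps$ on the $j$th cell for some value $p_j$ of $\nabla u$. Choose $\ell_j\ge1/\eps$ with $\log\mathcal V(p_j,\eps,\ell_j)\ge\ell_j^d(\sigma(p_j)-\eps)$.

Pack the part of $P_N$ in the $j$th dilated cell with disjoint tiles. Each tile is a cube $y+\{1,\dots,\ell_j\}^d$ surrounded by a margin of width $\lceil(d+1)\eps\ell_j/c_0\rceil$. By \eqref{EqBoundary}, the cubes can be made to cover all but $O(\eps N^d)$ boxes.

On each cube take the function $Nu(y/N)+g(\cdot-y)$, where $g$ is any function counted by $\mathcal V(p_j,\eps,\ell_j)$. It differs from $Nu(\cdot/N)$ by at most $(d+1)\eps\ell_j$. So the margins guarantee monotonicity on the union of the cubes, and the values lie in $[0,N]$ for large $N$. Lemma \ref{LemVolumes}(3) extends these functions to $P_N$. Letting $N\to\infty$ and then $\eps\to0$ gives $\liminf f_N(a)\ge\int_\Omega(\sigma(\nabla u)+au)$.

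\emph{Upper bound.} Pass to a subsequence realizing $\limsup f_N(a)$. Monotone functions $\R^d\to[0,1]$ form a compact set in $L^1_{\rm loc}$. So, along a further subsequence, there are a monotone $u_0$ and $r_N\to0$ such that the convex sets
\[
\mathcal K_N=\big\{T\in\mathcal O(P_N):\ \|T(\lceil N\cdot\rceil)-u_0\|_{L^1([-1,2]^d)}\le r_N\big\}
\]
carry a fraction $e^{-o(N^d)}$ of the integral defining $f_N(a)$. It remains to bound $\vol(N\mathcal K_N)$.

Fix a small $q>0$. Let $A$ be the set of $x$ such that $x+v\in P_N$ for all integer $v\in[0,qN]^d$, and let $\mathcal K^v=\{T(\cdot+v)|_A:T\in\mathcal K_N\}$. Take a smooth probability density $w$ supported in $[0,q]^d$, weights $w_v\propto w(v/N)$ with sum $1$, and any fixed $u_1\in\mathcal S$. Consider the Minkowski combination
\[
\mathcal K'=(1-q)\sum_vw_v\mathcal K^v+qu_1(\cdot/N).
\]
By \eqref{EqBoundary}, Lemma \ref{LemVolumes}(2) and the Brunn--Minkowski inequality,
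\[
\log\vol(N\mathcal K_N)\le\log\vol(N\mathcal K')+Cq\log(1/q)N^d.
\]
The members of $\mathcal K'$ are monotone, and after rescaling they are within $o(1)$ in $L^1$ of
\[
u(x)=(1-q)\int u_0(x+v)w(v)\,dv+qu_1(x),\qquad u\in\mathcal S.
\]
Let $A'$ be the set of points of $A$ at $\ell^\infty$-distance more than $qN$ from its complement. A monotone function at $x$ lies between its averages over small cubes below and above $x$. Hence on $A'$ the members of $\mathcal K'$ are uniformly within $o(1)$ of $u(\cdot/N)$.

Tile $A'$, up to $O(\rho N^d)$ points, by cubes of side $\ell=\lfloor\rho N\rfloor$, where $\rho<q$. On each cube, all members of $N\mathcal K'$ are within $C_u\rho\ell$ of one tangent plane of $Nu(\cdot/N)$. Apply Lemma \ref{LemVolumes}(2) and \eqref{EqUniform}, and let $N\to\infty$ and then $\rho\to0$. The part of $\Omega$ left uncovered has volume $O(q)$, and $\sigma(\nabla u)\ge\log(cq)$ there. Therefore
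\[
\limsup N^{-d}\log\vol(N\mathcal K_N)\le\int_\Omega\sigma(\nabla u)+Cq\log(1/q).
\]
As $q\to0$ we have $\int_\Omega au\to\int_\Omega au_0$, so $\limsup f_N(a)\le f(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLLN}]
The first claim is the case $a=0$. For $|s|\,\|a\|_\infty\le1$, the law of $G$ tilted by $\exp(s\sum_xa(x/N)\Phi(G_x))$ satisfies (T2) with $\rho=3/4$, because $|\Phi''|\le1/4$. So the convex functions $s\mapsto f_N(sa)$ have uniformly bounded second derivatives near $0$. It follows that $s\mapsto f(sa)$ is differentiable at $0$, and that $N^{-d}\sum_xa(x/N)T_x$ converges in probability to this derivative.

This holds for every $a$. By compactness of the set of monotone functions, $T(\lceil N\cdot\rceil)$ converges in probability in $L^1(\Omega)$ to a deterministic function $u_\Omega$. So does $L(\lceil N\cdot\rceil)/n$, since $\max_m|U_m-m/n|\to0$ in probability.

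Finally, let $u_j$ be a maximizing sequence. The inequality $\int_\Omega(\sigma(\nabla u_j)+sau_j)\le f(sa)$, for small $s$ of both signs, gives $\int_\Omega au_j\to\int_\Omega au_\Omega$. By compactness, $u_j\to u_\Omega$ in $L^1(\Omega)$.
\end{proof}

\section{CLT: Proof of Theorem \ref{ThmCLT}}\label{SecCLT}

In this section $d\ge3$. We call $F=\sum_xf_x(T_x)$ \emph{admissible} if $|f_x'|\le C$ and $|f_x''|\le CN^{1/2}$ for all $x$. Put $\omega=\Phi'\circ\Phi^{-1}$.

\subsection{Tableaux with bounded clusters}

\begin{proposition}\label{PropCLT}
Fix $K$ and let $N^{-5/4}\le\eta\le N^{-1}$. Let $Q\subset[1,N]^d$ be a skew diagram such that, with probability at least $1-N^{-20d}$, all $\eta$-clusters of $T^Q$ have at most $K$ boxes. Let $F$ be admissible.
\begin{enumerate}
\item Along any sequence with $\Var F\ge N^{d-1/10}$, we have $(F-\E F)/\sqrt{\Var F}\Rightarrow\mathcal N(0,1)$.
\item For every Lipschitz function $\psi$ on $[0,1]^d$,
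\[
\Big|\E\sum_x\psi(x/N)f_x'(T_x)\omega(T_x)\Big|\le C\,\frac{N^{d/2}\log^3N}{N\eta}\big(\Var F+N^{d-1}\big)^{1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Write $M=N^d$, $\Lambda=\log N$, $\gamma=\eta/\Lambda^3$ and $\alpha=\sqrt{1-\gamma^2}$. Note that $\gamma^{-2}\le M$ for large $N$.

\emph{Step 1: smoothing.} Let $Y=\alpha G+\gamma\xi$, where $\xi$ is an independent standard Gaussian vector. Let $F^\circ(y)=\sum_xf_x(\Phi(y_x))$, so that $F=F^\circ(G)$. We have $\E|Y-G|^2\le C\gamma^2M$. Applying (T2) to the pair $(G,\xi)$,
\begin{equation}\label{EqSmooth}
\Var\big(F^\circ(Y)-F\big)\le CN\gamma^2M\le CN^{d-1}.
\end{equation}
Given $Y=y$, the law $\nu_y$ of $G$ is $\mathcal N(\alpha y,\gamma^2I)$ conditioned on monotonicity. The density of $Y$ is $e^{-W}$ with $W$ smooth, and differentiation gives
\[
\nabla^2W(y)=I+\sA(y),\qquad\sA(y)=\alpha^2\gamma^{-4}\big(\gamma^2I-\Cov_{\nu_y}(G)\big).
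\]
The cone of monotone functions is invariant under adding constants, so the rows of $\sA(y)$ sum to $0$.

We need a formula for covariances. Let $G,G'$ be independent samples from any product measure with a density, conditioned on monotonicity. Join $x\lessdot z$ if $\max(G_x,G_x')>\min(G_z,G_z')$, and write $x\leftrightarrow z$ if two boxes are connected in the resulting graph. Given the unordered pairs $\{G_x,G_x'\}$, the allowed signs of $G-G'$ are exactly those that are constant on components, and all are equally likely. Hence
\begin{equation}\label{EqSwap}
\Cov(G_x,G_z)=\tfrac12\E\big[|G_x-G_x'|\,|G_z-G_z'|;\ x\leftrightarrow z\big].
\end{equation}
In particular, $\sA(y)$ is a graph Laplacian with nonnegative conductances, and $0\le\sA(y)\le\gamma^{-2}I$.

\emph{Step 2: the conductances vary slowly.} Call $y$ \emph{good} if both of the following hold:
\begin{itemize}
\item $\nu_y(|G-\alpha y|_\infty>\gamma\Lambda)\le M^{-20}$;
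\item the graph of pairs $x\lessdot z$ with $\alpha(y_z-y_x)\le4\gamma\Lambda$ has components of size at most $K$.
\end{itemize}
The unordered coordinates of $G$ are distributed as independent standard Gaussians. So $\Prob(|G-\alpha Y|_\infty>\gamma\Lambda)\le Ce^{-c\Lambda^2}$. Since $6\gamma\Lambda\le\eta$, the hypothesis gives $\Prob(Y\text{ is not good})\le2M^{-20}$.

Let $y$ be good, and let $|y'-y|_\infty\le\rho\le C\gamma/\Lambda^2$. By (T1), $\nu_{y'}$ lies stochastically between the translates of $\nu_y$ by $\pm\rho(1,\dots,1)$. So it gives mass at least $1-2M^{-20}$ to the set $\{|G-\alpha y|_\infty\le2\gamma\Lambda\}$. By (T2), conditioning on this set changes each covariance by $O(\gamma^2M^{-9})$.

On this set the constraints between different components hold automatically. The conditioned law is therefore a product over the components. On each component, the laws for $y'$ and for $y$ have density ratio $1+O(\rho\Lambda/\gamma)$. By \eqref{EqSwap} the same holds for the ratios of their covariances. Thus
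\begin{equation}\label{EqConductance}
\sA(y')=\sA^\circ(y')+O(M^{-6})\quad\text{in operator norm},
\end{equation}
where $\sA^\circ(y')$ is a Laplacian with conductances supported inside the components, and these conductances equal those of $\sA^\circ(y)$ up to factors $1+O(\rho\Lambda/\gamma)$.

\emph{Step 3: linear response.} Let $0<|s|\le\gamma/\Lambda^2$. The function $W-sF^\circ$ is uniformly convex and has Lipschitz gradient. Let $Y^s(t)$ and $Y^0(t)$, $t\in\R$, be the jointly stationary solutions of
\[
dY^s=-\nabla W(Y^s)\,dt+s\nabla F^\circ(Y^s)\,dt+\sqrt2\,d\mathbf B
\]
and of the same equation with $s=0$, driven by the same Brownian motion $\mathbf B$. They are obtained by starting at time $-\infty$, and $Y^s(t)$ has density proportional to $e^{sF^\circ-W}$. The difference quotient $w=(Y^s-Y^0)/s$ solves
\[
\dot w=-w-\bar\sA w+\nabla F^\circ(Y^s),\qquad\bar\sA=\int_0^1\sA(Y^0+\theta sw)\,d\theta.
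\]
Let $v$ be the stationary solution of $\dot v=-v-\sA(Y^0)v+\nabla F^\circ(Y^0)$. Both matrices are Laplacians, so the maximum principle gives $|w|_\infty,|v|_\infty\le C$. Taking the expectation of $\frac d{dt}|v|^2$ gives $\E\langle v,\sA(Y^0)v\rangle\le CM$. In the same way, $z=w-v$ satisfies
\begin{equation}\label{EqEnergy}
\E|z|^2+\E\langle z,\bar\sA z\rangle=\E\langle z,(\sA(Y^0)-\bar\sA)v\rangle+\E\langle z,\nabla F^\circ(Y^s)-\nabla F^\circ(Y^0)\rangle.
\end{equation}

Put $\kappa=|s|\Lambda/\gamma$. When $Y^0$ is good, Step 2 applies with $\rho=C|s|$. The Cauchy--Schwarz inequality over edges then gives
\[
|\langle z,(\sA(Y^0)-\bar\sA)v\rangle|\le\langle z,\bar\sA z\rangle+C\kappa^2\langle v,\sA(Y^0)v\rangle+CM^{-5}.
\]
When $Y^0$ is not good, the left side is at most $CM^2$. The last term of \eqref{EqEnergy} is at most $\frac12\E|z|^2+CNs^2M$, and $Ns^2\le\kappa^2$. Hence
\[
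\E|z|^2\le C(\kappa^2M+M^{-5}).
\]

Let $\Psi(s)=\log\E e^{sF^\circ(Y)}$, so that $\Psi'(s)=\E F^\circ(Y^s)$. Taylor's formula and the last bound give
\[
\frac{\Psi'(s)-\Psi'(0)}s=\E\langle\nabla F^\circ(Y^0),v\rangle+O(\kappa M+M^{-2}).
\]
The first term on the right does not depend on $s$. Letting $s\to0$ shows that it equals $\Var F^\circ(Y)+O(M^{-2})$. Integrating,
\[
\Psi(s)-s\Psi'(0)=\tfrac12s^2\Var F^\circ(Y)+O\big(|s|^3M\Lambda/\gamma+s^2M^{-2}\big).
\]
Under the assumption of (1), take $s=r/\sqrt{\Var F}$ with $r$ fixed. Since $d\ge3$, this is in the allowed range. The error is $O(N^{5/4+3/20-d/2}\Lambda^4)=o(1)$. Together with \eqref{EqSmooth} this proves (1).

\emph{Step 4: the variance.} Regard $\psi(\cdot/N)$ as a vector $\psi\in\R^Q$. Integration by parts gives
\[
\E\langle\psi,\nabla F^\circ(Y)\rangle=\Cov\big(F^\circ(Y),\langle\psi,\nabla W(Y)\rangle\big),\qquad\Var\langle\psi,\nabla W(Y)\rangle=\E\langle\psi,(I+\sA(Y))\psi\rangle.
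\]
On each component in Step 2, $\psi$ varies by $O(1/N)$. So by \eqref{EqConductance} the last expectation is at most $CM/(N\gamma)^2$. Replacing $Y$ by $G$ in $\E\langle\psi,\nabla F^\circ(Y)\rangle$ costs $O(N^{1/2}\gamma M)=O(N^{d-1/2})$. Now (2) follows from the Cauchy--Schwarz inequality and \eqref{EqSmooth}.
\end{proof}

\subsection{From standard to Poissonized tableaux}
From now on $P=P_N$ is as in Theorem \ref{ThmCLT}.

\begin{lemma}\label{LemDePoisson}
There are functions $h=h_N$ on $[0,1]$ such that $F=\sum_x\big(\varphi(x/N,T_x)-h(T_x)\big)$ is admissible, $h'$ has uniformly bounded total variation, and $\Var(X_N(\varphi)-F)\le CN^{d-1}$.
\end{lemma}

\begin{proof}
Let $t_m=m/(n+1)$, $x_m=L^{-1}(m)$ and $b_m=\partial_t\varphi(x_m/N,t_m)$. Take the step function equal to $\E b_m$ on $[t_m,t_{m+1})$ and to $0$ elsewhere. Let $h'$ be its convolution with a smooth kernel of width $N^{-1/2}$. Then $F$ is admissible.

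We expand each $U_m$ around $t_m$. The sum $\sum_m(U_m-t_m)^2$ is bounded in $L^2$. So, up to a constant and an error of size $O(N^{1/2})$ in $L^2$,
\[
F-X_N(\varphi)=\sum_m\big(b_m-h'(t_m)\big)(U_m-t_m).
\]
Sum by parts to express this through the spacings $U_j-U_{j-1}$. Given $L$, its second moment is at most $n^{-2}\sum_jS_j^2$, where $S_j=\sum_{m\ge j}(b_m-h'(t_m))$. By construction $|\E S_j|\le CnN^{-1/2}$.

To bound $\Var S_j$, write $\sum_{m\ge j}b_m$ as a sum over boxes. Replace the indicator of $t_m\ge t_j$ by an $n^{1/4}$-Lipschitz cutoff, and then replace $t_m$ by $U_m$. Each change costs $O(n^{3/4})$ in $L^2$, and the result has variance $O(n^{3/2})$ by (T2). Hence $\Var(X_N(\varphi)-F)\le C(n/N+n^{1/2}+N)\le CN^{d-1}$.

For the total variation, let $\iota_m$ be the involution that exchanges the entries $m$ and $m+1$ unless $x_m\lessdot x_{m+1}$. It preserves the uniform measure, so
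\[
|\E b_{m+1}-\E b_m|\le C/n+CN^{-1}\Prob(x_m\lessdot x_{m+1}).
\]
Apply $\iota_1,\iota_2,\dots$ in turn, and follow the box that holds $m$ just before $\iota_m$ is applied. This box stays in place when the exchange is made. Otherwise it moves up by one step, which can happen at most $dN$ times. The tableau is uniform at every stage, so $\sum_m\Prob(x_m\lessdot x_{m+1})\le dN$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmCLT}}
Let $F=\sum_xf_x(T_x)$ be given by Lemma \ref{LemDePoisson}. It suffices to prove the three claims for $F$. Claim (1) follows from (T2).

Let $\eps\le1/(108d)$, and let $\eta$ and $\tau_*$ be as in Corollary \ref{CorClusters}. Let $\mathcal G$ be generated by the sets $P^-=\{T\le\tau_*\}$ and $P^+=\{T\ge1-\tau_*\}$. Given $\mathcal G$, the function $(T-\tau_*)/(1-2\tau_*)$ is the Poissonized tableau of the skew diagram $Q=P\setminus(P^-\cup P^+)$, and it is independent of the other entries. By Corollary \ref{CorClusters} and Markov's inequality, $Q$ satisfies the hypothesis of Proposition \ref{PropCLT} with probability at least $1-N^{-d}$.

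\emph{Proof of (2).} Take $\eps=1/(108d)$ and $c_d=\eps^2/3$. Let $\hat T$ be $T$ truncated to $[\tau_*,1-\tau_*]$, and let $\hat F=\sum_xf_x(\hat T_x)$. By (T2), $\Var(F-\hat F)\le C\tau_*n$, which is negligible compared with $nN^{-c_d}$. We show that the conditional mean and variance of $\hat F$ are nearly deterministic.

By (T1), the conditional law of $\hat T$ increases stochastically when $P^-$ shrinks or $P^+$ grows. Let $g$ be $1$-Lipschitz for the $\ell^1$ norm. Then $\sum_x\hat T_x\pm g(\hat T)$ are increasing in $\hat T$. So their conditional expectations are increasing functions of $T$, and are positively correlated. This says that
\begin{equation}\label{EqNewman}
\Var\E[g(\hat T)\mid\mathcal G]\le\Var\E\Big[\sum_x\hat T_x\Bigm|\mathcal G\Big]=(\tfrac12-\tau_*)^2\Var\big(|P^+|-|P^-|\big)\le\tau_*n.
\end{equation}
Apply \eqref{EqNewman} to $\hat F$ and to $\min((\hat F-\E\hat F)^2,n\log^2n)$, whose Lipschitz constants are $O(1)$ and $O(\sqrt n\log n)$. The truncation is negligible by the Gaussian tails in (T2). We obtain, in $L^1$,
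\[
\E[\hat F\mid\mathcal G]=\E\hat F+O(\sqrt{\tau_*n}),\qquad\Var(\hat F\mid\mathcal G)=\Var\hat F+O(n\sqrt{\tau_*}\log n).
\]
Since $\sqrt{\tau_*}=N^{-\eps^2/2}$, these errors are $o(\sqrt{\Var\hat F})$ and $o(\Var\hat F)$. Proposition \ref{PropCLT}(1), applied conditionally on $\mathcal G$, now gives (2).

\emph{Proof of (3).} It suffices to find, in any subsequence, a further subsequence along which the claim holds. As $h_N'$ has bounded variation, we may assume that $h_N'\to g$ in $L^1[0,1]$, with $g$ bounded. The entry of $T$ at a uniformly chosen box is uniform on $[0,1]$, and so is the value of $u_\Omega$ at a uniform point of $\Omega$. We can therefore approximate $g$ in $L^1$ by continuous functions and apply Theorem \ref{ThmLLN}. For smooth $\psi$ this gives
\[
N^{-d}\,\E\sum_x\psi(x/N)f_x'(T_x)\omega(T_x)\longrightarrow\int_\Omega\psi(x)\big[\partial_t\varphi(x,u_\Omega)-g(u_\Omega)\big]\omega(u_\Omega)\,dx.
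\]
By hypothesis, some $\psi$ makes this limit nonzero. The limit is unchanged if we sum only over $Q$ and replace $\omega(T_x)$ by $(1-2\tau_*)\,\omega\big((T_x-\tau_*)/(1-2\tau_*)\big)$.

Apply Proposition \ref{PropCLT}(2) conditionally on $\mathcal G$ and take expectations. Since $\E\Var(\hat F\mid\mathcal G)\le\Var F$, we get
\[
cN^d\le CN^{d/2+27d\eps}(\log N)^3\big(\Var F+N^{d-1}\big)^{1/2}.
\]
As $\eps$ can be arbitrarily small, $\Var F\ge N^{d-o(1)}$. \qed

\section{Proofs of applications}\label{SecProofApp}

It remains to prove Theorem \ref{ThmPlancherel}. The formula in Theorem \ref{ThmLLN} defines $S(\Omega)$ for every bounded down-set $\Omega\subset[0,\infty)^d$, and by rescaling the theorem applies to all of them. The homogeneity of $\sigma$ and \eqref{EqFishburn} give
\begin{equation}\label{EqS}
S(r\Omega)=r^d\big(S(\Omega)-|\Omega|\log r\big),\qquad S(\Omega\cup\Omega')+S(\Omega\cap\Omega')\ge S(\Omega)+S(\Omega').
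\end{equation}
Let $s_*$ be the supremum of $S$ over bounded down-sets of volume $1$.

Let $\lambda$ be a diagram with $n=N^d$ boxes. For $R\ge1$, put $\lambda^R=\lambda\cap[1,RN]^d$ and $q=|\lambda\setminus\lambda^R|/n$. Each box of $\lambda\setminus\lambda^R$ lies on a coordinate line containing more than $RN$ boxes of $\lambda$, and there are at most $dn/(RN)$ such lines. By Lemma \ref{LemVolumes}(1),
\begin{equation}\label{EqTail}
\frac1n\log\big(N^nZ(\lambda)\big)\le\frac1n\log\big(N^{|\lambda^R|}Z(\lambda^R)\big)+q\log\frac{ed}{Rq}.
\end{equation}
For $R=1$ the right side is bounded above, again by Lemma \ref{LemVolumes}(1). So $s_*<\infty$.

\begin{lemma}\label{LemUnique}
There is a down-set $\Omega_d$ of volume $1$ such that $\Omega_j\to\Omega_d$ whenever $|\Omega_j|\to1$ and $S(\Omega_j)\to s_*$.
\end{lemma}

\begin{proof}
By \eqref{EqS}, a down-set of volume $v$ satisfies $S\le v(s_*-d^{-1}\log v)$. This function of $v$ has a strict global maximum $m_*$ at $v_*=e^{ds_*-1}$. Put $r=v_*^{1/d}$.

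For two sequences as in the statement, $S(r\Omega_j)$ and $S(r\Omega_j')$ tend to $m_*$. By \eqref{EqS}, so do $S(r\Omega_j\cup r\Omega_j')$ and $S(r\Omega_j\cap r\Omega_j')$. Hence the union and the intersection both have volume tending to $v_*$, and $|\Omega_j\triangle\Omega_j'|\to0$. Applying this to pairs of subsequences shows that all such sequences are Cauchy and have a common limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPlancherel}]
By Theorem \ref{ThmLLN}, the maximum over $\lambda$ of the left side of \eqref{EqTail} is at least $s_*-o(1)$. There are only $\exp(O(n^{1-1/d}))$ diagrams with $n$ boxes \cite{BPA}. So under $\Prob_{n,\beta}$ the left side is at least $s_*-o(1)$ with probability tending to $1$. It thus suffices to show that $N^{-1}\lambda_n\to\Omega_d$ for every deterministic sequence with this property.

Any subsequence has a further subsequence along which $N^{-1}\lambda_n^R$ converges, for each integer $R$, to a down-set $\Omega^R$. Let $1-q_R$ be its volume. From \eqref{EqTail} and the bound on $S$ in the proof of Lemma \ref{LemUnique},
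\[
s_*\le S(\Omega^R)+q_R\log\frac{ed}{Rq_R},\qquad S(\Omega^R)\le(1-q_R)s_*+\frac{q_R}d.
\]
Together these give $q_R\le C/R$, and the first gives $S(\Omega^R)\ge s_*-d/R$. By Lemma \ref{LemUnique}, $\Omega^R\to\Omega_d$ as $R\to\infty$. Since $q_R\to0$, we conclude that $N^{-1}\lambda_n\to\Omega_d$.
\end{proof}

\end{document}
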